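\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\Ss}{\mathbb S}\newcommand{\eps}{\varepsilon}
\newcommand{\hcal}{\mathcal H}\newcommand{\ccal}{\mathcal C}
\newcommand{\ncal}{\mathcal N}\newcommand{\dcal}{\mathcal D}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{The genus of the giant nodal component of random spherical harmonics on $\Ss^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a random spherical harmonic of degree $N$ on $\Ss^3$ has, with overwhelming probability, a nodal component of genus $\asymp N^3$, as proposed by Sarnak. This component is the common boundary of two nodal domains of volume $\asymp1$. The same holds for every Gaussian mixture of equivariant harmonics in which the highest equivariance degrees have variances comparable to the standard ones.
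\end{abstract}

\maketitle

\section{Introduction and statements of the results}

Jung and Zelditch \cite{JZ} studied Gaussian spherical harmonics $\psi_N^m$ of degree $N$ on $\Ss^3$ which transform by $e^{im\vartheta}$ under the Hopf action. For $m\ne0$ they showed that the nodal set of $\Re\psi_N^m$ is almost surely connected, and that its expected genus has order $N^3$ when $m/N$ stays away from $0$ and $1$. Their motivation was the standard ensemble, in which all $m$ are present. There the nodal set has $\asymp N^3$ components \cite{NS}, but simulations by Barnett, Konrad and Jin show one giant component, and Sarnak proposed that its expected genus has order $N^3$ (see \cite[\S1]{JZ}).

Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} have since constructed unbounded nodal hypersurfaces in $\R^d$, $d\ge3$, for fields with positive and rapidly decaying correlations, and Rivera \cite{Ri} treated monochromatic waves in large dimension. The scaling limit on $\Ss^3$ has covariance $\sin|X|/|X|$ and is covered by neither result. Wigman \cite{Wi} found asymptotics for the Betti numbers of the bounded nodal components. Muirhead and Wigman \cite{MW} studied giant excursion components on $\Ss^2$ at non-zero levels.

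In this article we prove Sarnak's proposal, for a class of ensembles which need not be isotropic. Take the $\psi_N^m$ independent, with $\Re\psi_N^m$ of variance one, and put
\[
u=\sum_{0\le m\le N,\ 2\mid N-m}a_m\Re\psi_N^m,\qquad \sum a_m^2=1 .
\]
Our only assumption is that, for a fixed $\sigma\in(0,1)$,
\begin{equation}\label{A}
\sigma\le Na_m^2\le\sigma^{-1}\qquad\text{whenever } m\ge(1-\sigma)N.
\end{equation}
The standard ensemble has $a_m^2=2/(N+1)$ for $m>0$ and satisfies \eqref{A} with $\sigma=1/2$.

\begin{theorem}\label{MAIN}
There are $c,N_0>0$, depending only on $\sigma$, with the following property. Assume \eqref{A}, $N\ge N_0$ and $(\log N)^{40}\le r\le N$. With probability at least $1-\exp(-r^{1/40})$, $u$ has a positive nodal domain $D^+$ and a negative nodal domain $D^-$ such that:
\begin{itemize}
\item[(i)] each of $D^\pm$ fills at least a fraction $c$ of every ball of radius $r/N$, and $\partial D^+\cap\partial D^-$ is a single connected component $\Sigma$ of the nodal set;
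\item[(ii)] the part of $\Sigma$ in every ball of radius $r/N$ has genus at least $cr^3$.
\end{itemize}
The largest genus $g_{\max}$ of a nodal component therefore satisfies
\[
\PP\big(cN^3\le g_{\max}\le16N^3\big)\ge1-\exp(-N^{1/40}),\qquad \E\,g_{\max}\asymp N^3 .
\]
\end{theorem}

The theorem also applies to $\Re\psi_N^m$, $m\le(1-\delta)N$, plus an arbitrarily small fixed multiple of an independent standard harmonic. So such a perturbation does not lower the order of the genus, as was speculated in \cite{JZ}.

The topological part of the proof is the following simple fact.

\begin{lemma}\label{LINK}
Let $\Sigma\subset\Ss^3$ be a smooth closed connected surface and $B$ an open ball. If $B$ contains closed curves $\gamma^\pm$ on opposite sides of $\Sigma$ with non-zero linking number, then $\Sigma\cap B$ has positive genus.
\end{lemma}

The probabilistic part is to produce linked curves everywhere inside the same two nodal domains. Let $F$ be a scaling limit of $u$, defined on $\R^2\times\R$. On a plane, the symmetry $F\mapsto-F$ suggests that level $0$ is only critical for percolation. The key point is that $F$ gains a fixed amount on a suitable random surface.

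\begin{prop}\label{SHEET}
There are $\eps>0$ and a coupling of $F$ with smooth random functions $U:\R^2\to(-3\pi,3\pi)$ and $b:\R^2\to\R$ such that
\[
F(x,U(x))\ge b(x)+4\eps\qquad\text{for all }x\in\R^2,
\]
and the law of $b$ is invariant under $b\mapsto-b$ and under the symmetries of a square grid.
\end{prop}

To show that $\{b>-\eps\}$ percolates we adapt the strategy of Muirhead, Rivera and Vanneuville \cite{MRV}, which combines superconcentration \cite{Ch} with Tassion's crossing argument \cite{Ta}. We decouple distant regions as in Muirhead \cite{Mu}. The return to $\Ss^3$ uses stability under perturbation, in the spirit of Nazarov and Sodin, and a binary renormalization of the kind used by Sznitman \cite{Sz}.

One also expects that $g_{\max}/N^3$ converges and that every other component has genus $o(N^3)$. We prove neither. The missing ingredient is uniqueness of the unbounded positive nodal domain of $F$; the uniqueness theorem of Severo \cite{Se} does not cover monochromatic fields.

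\section{Background and notations}

The letters $c,C$ denote positive constants which may change from line to line, and $\hcal_N$ is the space of real spherical harmonics of degree $N$. Since $u(p)$ has positive variance at each $p$, Sard's theorem shows that $0$ is almost surely a regular value of $u$.

\subsection{Coordinates on $\Ss^3$ and the covariance kernel}
View $\Ss^3$ as the unit quaternions $z_1+z_2j$, with Hopf action $p\mapsto e^{i\vartheta}p$. The law of $u$ is invariant under $U(2)$, which contains the right translations. Identify $X=(x,t)\in\R^2\times\R$ with $ti+x_1j+x_2k$, and set
\[
[X]_p=\exp(X/N)\,p,\qquad f_p(X)=f([X]_p).
\]
The law of $u_p$ does not depend on $p$. We write $B(X,\rho)$ for Euclidean balls and $B_p(\rho)$ for the ball of radius $\rho/N$ about $p$. For $|X|,|X'|\le N^{2/3}$,
\begin{equation}\label{BCH}
[X']_{[X]_p}=\big[X+X'+O(|X||X'|/N)\big]_p .
\end{equation}

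\begin{lemma}\label{DECAY}
If the Hopf fibers through $p$ and $p'$ are at distance $d/N$, with $d\le N^{2/3}$, then $|\E\,u(p)u(p')|\le C(1+d)^{-1/4}$.
\end{lemma}

\begin{proof}
We may assume that $d$ is large, $p'=1$, and $p$ has $z_1=e^{i\varphi}\cos\theta$ with $\theta=d/N$. The covariance of $\Re\psi_N^m$ is $y(\theta)\cos m\varphi$, where $|y|\le1$ and $|y'|\le N+1$. For $v=y\sqrt{\sin2\theta}$ the eigenvalue equation reads
\[
v''+Vv=0,\qquad V=(N+1)^2-\frac{m^2}{\cos^2\theta}+\frac1{\sin^22\theta}.
\]
Since $V$ decreases on $(0,\pi/4)$, so does $Vv^2+v'^2$, which is $O(N)$ at $\theta=1/N$. If $1-m^2/N^2\ge d^{-1/2}$, then $V(d/N)\ge\frac12N^2d^{-1/2}$, and so $y(d/N)^2\le Cd^{-1/2}$. By \eqref{A}, the remaining $a_m^2$ sum to $O(d^{-1/2})$.
\end{proof}

\subsection{The scaling limit}\label{LIMIT}
All derivatives of $u_p$ have bounded variance on compact sets. Hence any sequence of ensembles satisfying \eqref{A}, with $N\to\infty$, has a subsequence along which $u_p$ converges in law in $C^\infty_{\rm loc}(\R^3)$. It suffices to prove Theorem \ref{MAIN} along such a subsequence, with constants depending on it: if no uniform constants existed, we could apply this to a sequence of counterexamples with $c\to0$.

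The limit $F$ is a centered Gaussian solution of $\Delta F+F=0$, hence analytic. It is stationary by \eqref{BCH}, and
\begin{equation}\label{K}
|\E F(0)F(x,t)|\le C(1+|x|)^{-1/4}.
\end{equation}
Thus $F$ is mixing under horizontal translations. Its spectral measure lives on $\Ss^2$ and is invariant under rotations about the vertical axis, hence also under reflections in vertical planes. Its vertical marginal is the limit of $\frac12\sum a_m^2(\delta_{m/N}+\delta_{-m/N})$. By \eqref{A}, the spectral measure therefore dominates a multiple of area on two polar caps.

\subsection{Gaussian inequalities}
Let $P_t$ be the Ornstein--Uhlenbeck semigroup of a Gaussian space. We use the following standard facts (see \cite{Ch}):
\[
\Cov(\Psi,\Psi')=\int_0^\infty e^{-t}\,\E\langle\nabla\Psi,P_t\nabla\Psi'\rangle\,dt,\qquad
\Var\Psi\le\E|\nabla\Psi|^2,\qquad \|\Psi-P_t\Psi\|_2^2\le t\,\E|\nabla\Psi|^2,
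\]
and hypercontractivity, $\|P_t\Psi\|_2\le\|\Psi\|_{1+e^{-2t}}$. If $\Psi$ is $\Lambda$-Lipschitz, then $\PP(\Psi\ge\E\Psi+t)\le e^{-t^2/2\Lambda^2}$. The expected maximum of $J$ such variables exceeds their largest mean by at most $\Lambda\sqrt{2\log J}$. Finally, $\PP(\omega+h\in E)^2\le e^{\|h\|^2}\PP(\omega\in E)$ for $h$ in the Cameron--Martin space.

\section{Genus and linking: Proof of Lemma \ref{LINK}}\label{GENUS}

Choose $2$-chains $S^\pm\subset B$ in general position with $\partial S^\pm=\gamma^\pm$. The $1$-chain $S^+\cap S^-$ has boundary $\pm(\gamma^+\cap S^-)\pm(S^+\cap\gamma^-)$. These two $0$-chains lie on opposite sides of $\Sigma$, and each has degree equal to the linking number up to sign. So $S^+\cap S^-$ has non-zero intersection number with $\Sigma$. Up to sign, this is the intersection number on $\Sigma\cap B$ of the cycles $S^+\cap\Sigma$ and $S^-\cap\Sigma$, which would vanish in genus zero. \qed

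We also record the upper bound. Stereographic projection turns the nodal set into the zero set of a polynomial of degree at most $2N$ on $\R^3$. By Milnor \cite{Mi}, its Betti numbers sum to at most $2N(4N-1)^2$. Hence $g_{\max}\le16N^3$ almost surely.

\section{A random sheet: Proof of Proposition \ref{SHEET}}

We shall choose $L$ large and then $a>0$ small. Until then, constants do not depend on $L$ or $a$.

\subsection{Nearly vertical waves}
Let $\omega_0$ be a smooth real radial function with small support in $\R^2$ and $\omega_0(0)=1$. For $\lambda>0$ and $w:\R^2\to\mathbb C$ put
\[
q_t(x)=\frac1{4\pi^2}\int\omega_0(k)e^{i(k\cdot x-t\sqrt{1-|k|^2})}dk,\qquad Qw(x,t)=\lambda\Re(q_t*w)(x).
\]
Let $W_1,W_2,W_3$ be independent white noises on the real Hilbert space $\mathfrak L=L^2(\R^2;\mathbb C)$. Each $QW_j$ is stationary, with bounded spectral density supported in the polar caps. We can therefore fix $\lambda$ so small that
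\[
Z=Y+Q(W_1+W_2+W_3)
\]
has the law of $F$, for an independent centered Gaussian field $Y$ whose law is invariant under horizontal isometries.

For $|t|\le3\pi$ the $q_t$ are uniformly Schwartz, and $\int q_t=e^{-it}$. So for such $t$, and any weight with $\varpi(x+y)\le C(1+|y|)^4\varpi(x)$,
\begin{equation}\label{Q}
|w|\le\varpi\ \Rightarrow\ |Qw|\le C\varpi,\qquad
|\nabla w|\le\varpi/L\ \Rightarrow\ |Qw-\lambda\Re(we^{-it})|\le C\varpi/L .
\end{equation}
Thus $Qw$ is positive along $t=\arg w(x)$ when $w$ varies slowly and stays away from zero. At a zero of $w$ this surface would become a helicoid, as in \cite{JZ}. We now construct a random $w$ without zeros.

\subsection{The height function}
Call the vertices, edges and faces of the grid $L\Z^2$ \emph{blocks} of type $1,2,3$. To each block $A$ attach a smooth compactly supported $\chi_A\ge0$, obtained by dilating a fixed family by $L$. We require that the symmetries of the grid permute the $\chi_A$, that blocks of the same type have disjoint supports, and that $\sum\chi_A\ge1$.

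Let $\Phi$ be the normal distribution function, and let $g_A$ be standard normal variables, independent of each other and of $(Y,W)$. Put
\[
\theta_A=2\Phi(g_A)-1,\qquad \gamma_A=1-2|\theta_A|+i\theta_A .
\]
Then $\Re\gamma_A$ is symmetric, and $\Im\gamma_A$ is symmetric conditionally on $\Re\gamma_A$. Also $\gamma_A$ lies in a compact set disjoint from $(-\infty,0]$. So there is $c_0\in(0,1)$ with $|\rho+\chi\gamma_A|\ge c_0(\rho+\chi)$ for all $\rho,\chi\ge0$.

Starting from the constants $\zeta_0=c_0^3/2$ and $U_0=0$, define
\[
\zeta_j=\zeta_{j-1}+e^{iU_{j-1}}\sum_{A\text{ of type }j}\chi_A\gamma_A,\qquad U_j=U_{j-1}+\operatorname{Arg}(\zeta_j/\zeta_{j-1}).
\]
Inductively, $\zeta_j/\zeta_{j-1}\notin(-\infty,0]$, $\zeta_j=|\zeta_j|e^{iU_j}$, and $|\zeta_j|\ge c_0(|\zeta_{j-1}|+\sum_{\text{type }j}\chi_A)$. Set $U=U_3$. Then
\begin{equation}\label{ZETA}
|U|<3\pi,\qquad \Re\big((\zeta_3-\zeta_0)e^{-iU}\big)\ge c_0^3-\zeta_0=\zeta_0 .
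\end{equation}
The $k$-th derivatives of $\zeta_j$ and $U_j$ are $O(L^{-k})$. Their values at $x$ are Lipschitz functions of the at most three $g_A$ with $\chi_A(x)\ne0$.

\subsection{A displacement which preserves the Gaussian law}
For $z\in\R$ and $|s|\le1/2$ let
\[
S(z)=\Phi^{-1}\Big(\frac{\Phi(z-s)+\Phi(z+s)}2\Big),\qquad \Gamma(z,s)=S(z+s)-z .
\]
The odd increasing map $S$ carries the law of a standard normal variable plus an independent fair $\pm s$ to the standard normal law. Hence $z+\Gamma(z,s)$ is standard normal whenever $z$ is standard normal and $s$ is independent and symmetric.

We have $1-s^2\le S'\le1$. The upper bound is the concavity of $\Phi'\circ\Phi^{-1}$. For the lower bound we use Caffarelli's theorem \cite{Ca}: the increasing map from the standard normal law to a density $e^{-V}$ with $V''\ge\alpha>0$ is $\alpha^{-1/2}$-Lipschitz. It applies to $S^{-1}$, with $V''=1-s^2/\cosh^2(sz)$. Direct differentiation also gives $0\le\partial_s\Gamma\le2S'(z+s)\le2$. So the even and odd parts of $\Gamma$ in $z$ satisfy
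\begin{equation}\label{GAMMA}
|\Gamma^e-s|\le|s|^3,\qquad|\Gamma^o|\le2|s|,\qquad|\partial_z\Gamma^o|\le s^2,\qquad|\partial_s\Gamma^o|\le2 .
\end{equation}
For complex $z,s$ we apply these functions to real and imaginary parts separately.

For $A$ of type $j$ let $n_A=\|\chi_A\|_2\asymp L$ and
\[
e_A=e^{iU_{j-1}}\chi_A/n_A,\qquad \xi_A=W_j(e_A)+iW_j(ie_A),\qquad s_A=an_A\gamma_A,
\]
and set $\widetilde W_j=W_j+\sum_{\text{type }j}\Gamma(\xi_A,s_A)e_A$.

Condition on $Y$ and on all variables of types less than $j$. The vectors $e_A,ie_A$ of type $j$ are then fixed and orthonormal. The coordinate $\widetilde W_j(e_A)$ is standard normal, because $\Re s_A$ is symmetric. Given $\Re\xi_A$ and $\Re s_A$, so is $\widetilde W_j(ie_A)$. Different blocks are independent, and the rest of $W_j$ is unchanged. Thus $\widetilde W_1,\widetilde W_2,\widetilde W_3$ are white noises, independent of each other and of $Y$, and we may take
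\[
F=Y+Q(\widetilde W_1+\widetilde W_2+\widetilde W_3),\qquad
b(x)=\Big(Z+Q\sum_A\Gamma^o(\xi_A,s_A)e_A\Big)(x,U(x)).
\]
The construction respects the symmetries of the grid, and $b$ changes sign with $(Y,W)$. Since $\sum s_Ae_A=a(\zeta_3-\zeta_0)$, the estimates \eqref{Q}--\eqref{GAMMA} give
\[
F(x,U(x))-b(x)=\Big(Q\sum_A\Gamma^e(\xi_A,s_A)e_A\Big)(x,U(x))\ge a\big(\lambda\zeta_0-C/L-Ca^2L^2\big).
\]
For $L$ large and $a$ small this proves the proposition, with $\eps=a\lambda\zeta_0/8<1$. \qed

\subsection{Shifts and derivatives of $b$}
Index the faces by $z\in\Z^2$, and regard a finitely supported sequence $w_z\ge0$ as a step function $w$. Let $\varpi(x)=\sum w_z(1+|x/L-z|^2)^{-2}$, and add $e^{iU}\varpi$ to $W_1$. By \eqref{Q} and \eqref{GAMMA}, $b$ increases by at least $(\lambda-C/L-Ca^2L^2)\varpi\ge\lambda\varpi/2$.

We now fix $L$, large enough also for the proof of Lemma \ref{BRIDGE}, and then $a$. Constants may depend on both from now on. The Cameron--Martin inequality, applied conditionally on $g$ to a multiple of the above shift, gives
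\begin{equation}\label{SHIFT}
\PP(b+w\in E)^2\le e^{C\sum w_z^2}\,\PP(b\in E)\qquad\text{for every increasing event }E.
\end{equation}

Let $D$ denote the gradient in $(Y,W)$, and $\partial_A=\partial/\partial g_A$. For any two samples $\omega,\omega'$,
\begin{equation}\label{DER}
|\langle Db(x)(\omega),Db(x')(\omega')\rangle|\le\frac C{(1+|x-x'|)^{1/4}},\qquad
|\partial_Ab(x)|\le\frac{M_A}{(1+\dist(x,A))^{10}},
\end{equation}
where each moment of $M_A$, conditionally on $g$, is bounded uniformly in $A$ and $g$.

Indeed, $Db(x)$ is the vector representing $Z(x,U(x))$ plus an element of $\mathfrak L^3$ bounded by $C(1+|x-\cdot|)^{-10}$. The $\mathfrak L^3$-component of the first vector obeys the same bound, so the first estimate follows from \eqref{K}. For the second, take $M_A$ to be a constant times
\[
1+\sup_{\operatorname{supp}\chi_A\times[-3\pi,3\pi]}|\partial_tZ|+\sum_{A'}|\partial_A\xi_{A'}| .
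\]
The sum has boundedly many non-zero terms, and given $g$ each $\partial_A\xi_{A'}$ is centered Gaussian with bounded variance.

\section{Percolation on the sheet}\label{PERC}

In this section the unit of length in the plane is $L$.

\subsection{Concentration of thresholds}
Call $\Psi=\Psi(b(x_1),\dots,b(x_n))$ \emph{admissible} if it is $C^1$ with values in $[0,1]$, $\partial_i\Psi\ge0$ and $\sum\partial_i\Psi\le1$. Let $\mu_z$ be the sum of $\partial_i\Psi$ over the $x_i$ in the half-open face $z$.

\begin{lemma}\label{VAR}
{\rm(a)} Uniformly over admissible $\Psi$, $\Var\Psi\to0$ as $\mu_*:=\sup_z\E\mu_z\to0$.

{\rm(b)} If admissible $\Psi,\Psi'$ depend on sets of diameter at most $10r$ at distance at least $r$, then $|\Cov(\Psi,\Psi')|\le Cr^{-1/4}$.
\end{lemma}

\begin{proof}
By \eqref{DER}, $|\partial_A\Psi|\le C\nu_AM_A$, where $\nu_A=\sum_z\mu_z(1+\dist(z,A))^{-10}$. Note that $\sum_A\nu_A\le C$ and $\E\nu_A\le C\mu_*$. Part (b) follows from the covariance formula: $D$ contributes $O(r^{-1/4})$ and the $\partial_A$ contribute $O(r^{-8})$.

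For (a), let $P$ be the semigroup at time $\tau$ in $(Y,W)$, and $P'$ the semigroup at time $\tau'\le\tau$ in $g$. Then $\|\Psi-P\Psi\|_2^2\le C\tau$. Conditionally on $g$, hypercontractivity and H\"older's inequality give
\[
\E[(P\partial_A\Psi)^2\mid g]\le C_\tau\E[\nu_A^2\mid g].
\]
Summing over $A$ yields $\|P\Psi-P'P\Psi\|_2^2\le C_\tau\tau'$.

Next, $\Var(P'P\Psi)\le\E|P'P\nabla\Psi|^2=\E\langle\nabla\Psi(\omega),\nabla\Psi(\omega')\rangle$ for a correlated pair $(\omega,\omega')$. By hypercontractivity this pair satisfies $\E[H(\omega)H'(\omega')]\le\|H\|_p\|H'\|_p$, with $p=1+e^{-2\tau'}$. Fix $p'\in(p,2)$ and $\rho\ge1$. Treating pairs of faces at distance greater than $\rho$ separately, we get
\[
\Var(P'P\Psi)\le C\rho^{-1/4}+C\rho^2\sum_z\|\mu_z\|_p^2+C\sum_A\|\nu_AM_A\|_p^2
\le C\rho^{-1/4}+C\rho^2\mu_*^{2/p-1}+C_{\tau'}\mu_*^{2/p'-1}.
\]
Let $\mu_*\to0$, $\rho\to\infty$, $\tau'\to0$ and $\tau\to0$, in this order.
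\end{proof}

The \emph{threshold} of a family of paths $\pi$ in a rectangle is $T=\sup_\pi\min_\pi b$. It is increasing in $b$ and commutes with adding constants. Interpolating $b$ on a fine triangulation and mollifying shows that, for $\kappa\le1$, $\min(\kappa,(T-\ell)_+)$ is an almost sure limit of admissible functionals. The next lemma replaces the FKG inequality.

\begin{lemma}\label{FKG}
If thresholds $T_1,\dots,T_k$ satisfy $\PP(T_i\ge0)\ge p>0$, then $\PP(\min T_i>-\kappa)\ge c(k,p,\kappa)>0$ for $\kappa\in(0,1]$.
\end{lemma}

\begin{proof}
Let $\Psi_i$ be an admissible approximation of $\min(\kappa,(T_i+\kappa)_+)$ with $\E\Psi_i\ge p\kappa/2$. For $\delta>0$, choose $w\ge0$, supported on the finitely many faces involved, to maximize
\[
\E\Psi_i(b+w)-\delta\sum w_z^2 .
\]
Then $\delta\sum w_z^2\le1$. Differentiating in $w_z$ shows that the admissible functional $\Psi_i(b+w)$ has $\E\mu_z\le2\delta w_z\le2\sqrt\delta$. By Lemma \ref{VAR}(a), for small $\delta=\delta(k,p,\kappa)$ it is at least $p\kappa/4$ with probability at least $1-1/(2k)$.

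Add the $k$ sequences $w$ and apply \eqref{SHIFT}. This gives $\PP(\min\Psi_i\ge p\kappa/4)\ge\frac14e^{-Ck^2/\delta}$. Now pass to the limit in the approximation.
\end{proof}

\subsection{Crossings}
\begin{lemma}\label{RSW}
Along a sequence of integers $r\to\infty$, the probability that $\{b>-\eps/2\}$ crosses $[0,2r]\times[0,r]$ lengthwise tends to $1$.
\end{lemma}

\begin{proof}
The choice of scales follows \cite{Ta}. Let $\kappa=\eps/4$, and let $T_n(I)$ be the threshold for paths in $[-n,n]^2$ from the left side to $\{n\}\times I$. Planar duality and the symmetries of $b$ give $\PP(T_n([-n,n])\ge0)\ge1/2$. Let $\alpha_n$ be the least integer $\alpha\ge1$ with $\PP(T_n([-\alpha,\alpha])\ge0)\ge1/4$. Since $1\le\alpha_n\le n$, infinitely many $n$ have $\alpha_{2n}\le4\alpha_n$. Fix one, and put $\alpha=\max(\alpha_n-1,1)$.

If $\alpha_n\ge2$, then $T_n([\alpha,n])$ and $T_n([-n,-\alpha])$ are each non-negative with probability at least $1/8$. If $\alpha_n=1$, we use instead $T_n([-1,1])$ and the minimum of $b$ on $\{n\}\times[-1,1]$. The latter is non-negative with probability bounded below, by \eqref{SHIFT}. In either case take these two thresholds, their mirror images in $x_1=0$, and the threshold for vertical crossings of $[-n,n]^2$. When all five exceed $-\kappa$, a path-connected set $H\subset\{b>-\kappa\}\cap[-n,n]^2$ meets the four segments $\{\pm n\}\times[\alpha,n]$ and $\{\pm n\}\times[-n,-\alpha]$.

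Since $\alpha_{2n}\le8\alpha$, some integer $y$ with $|y|\le2n$ has $\PP(T_{2n}([y-\alpha,y+\alpha])\ge0)\ge1/32$. After translation by $(-n,-y)$, the corresponding paths run in $\{x_1\le n\}$ from $x_1=-3n$ to $\{n\}\times[-\alpha,\alpha]$. Every such path meets $H$, and so does every mirror image of one. Lemma \ref{FKG}, applied to all seven thresholds, shows that the threshold $T$ for crossing a $6n\times5n$ lattice rectangle lengthwise has $\PP(T>-\kappa)\ge c$.

Let $\rho=\lfloor n/10\rfloor$, and average $\min(\kappa,(T+2\kappa)_+)$ over the translates by $\{1,\dots,\rho\}^2$. The average has mean at least $c\kappa$. By stationarity it is a limit of admissible functionals with $\mu_*\le\rho^{-2}$, so its variance tends to $0$. Hence, with probability tending to $1$, some translate is crossed by $\{b>-2\kappa\}$. This implies a lengthwise crossing of a fixed $(6n-\rho)\times(5n+\rho)$ rectangle. A bounded number of translates and quarter turns of that event give the claim, with $r=5n+\rho$.
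\end{proof}

Let $r_k=3^kr_0$, $\kappa_k=\eps/(4(k+1)^2)$, $\ell_0=-\eps/2$ and $\ell_{k+1}=\ell_k-\kappa_k>-\eps$. Let $p_k$ be the probability that $\{b>\ell_k\}$ fails to cross a $2r_k\times r_k$ lattice rectangle lengthwise. For a $6r_k\times r_k$ strip the failure probability is at most $9p_k$. The next rectangle contains two such strips at distance $r_k$. Applying Lemma \ref{VAR}(b) to their thresholds, truncated to $[\ell_{k+1},\ell_k]$, gives
\[
p_{k+1}\le81p_k^2+C\kappa_k^{-2}r_k^{-1/4}.
\]
With $r_0$ large and chosen by Lemma \ref{RSW}, induction yields $p_k\le3^{-k/5}/300$.

We now glue a bounded number of crossings at each scale. For $x\in\Z^2$, the following event $E_j(x)$ has probability at least $1-C3^{-j/5}$: for every $k\ge j$, $\{b>-\eps\}$ contains a circuit around $x$ in the square annulus of radii $r_k$ and $2r_k$, and consecutive circuits are joined in $\{b>-\eps\}$ inside the larger square. Likewise, almost surely $\{b>-\eps\}$ contains an unbounded path in each of $\{x_1<-2\}$ and $\{x_1>2\}$.

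By Proposition \ref{SHEET}, the intersection of $\{F>3\eps\}$ with the graph of $U$ therefore has a unique unbounded component. We call it the \emph{net} $\ncal$. It contains the lifts of all these circuits and paths.

\section{Two infinite clusters in $\R^3$}

Let $\ccal$ be the component of $\{F>3\eps\}\subset\R^3$ containing $\ncal$.

\begin{lemma}\label{CANON}
Almost surely $\ccal$ is a function $\ccal(F)$ of $F$ alone. For each $X\in\R^3$, $\ccal(F(X+\cdot))=\ccal(F)-X$ almost surely.
\end{lemma}

\begin{proof}
Given $(Y,\widetilde W)$, the $\theta_A$ can be sampled type by type. Within type $j$ they are independent, and the law of $\theta_A$ depends only on $\widetilde W_j(e_A)$ and $\widetilde W_j(ie_A)$. Use one fresh normal variable per block for this sampling. Let $\Xi$ consist of these variables and of $\widetilde W-\E[\widetilde W\mid F]$. Then $\Xi$ is a centered Gaussian family independent of $F$, and $\ccal=\ccal(F,\Xi)$ commutes with shifts by $L\Z^2$.

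Let $\Xi'$ be an independent copy of $\Xi$. The Gaussian system $(F,\Xi,\Xi')$ is mixing under these shifts, since its correlations tend to zero. The group $\R^3\times\R$ acts on it by translating $F$ and rotating the pair $(\Xi,\Xi')$. This action preserves the law, is continuous in probability, and commutes with the shifts. Consider the identity
\begin{equation}\label{ID}
\ccal(F,\Xi)=X+\ccal\big(F(X+\cdot),\ \Xi\cos s+\Xi'\sin s\big).
\end{equation}
Both sides are components of $\{F>3\eps\}$. Some fixed ball lies in $\ccal$ with positive probability. So for all small $(X,s)$ the two sides intersect, and hence coincide, with positive probability. The event \eqref{ID} is shift invariant, so this probability is $1$. By iteration, \eqref{ID} holds almost surely for every $(X,s)$. The cases $(0,\pi/2)$ and $(X,0)$ give the two claims.
\end{proof}

Put $\ccal^\pm=\ccal(\pm F)$. These sets are stationary, with density $\beta=\PP(0\in\ccal)>0$. For each height $t_0$, each of them almost surely contains a net, built as above, in the slab $|t-t_0|<3\pi$.

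By analyticity, $\ccal\cap B(X,\rho)$ has finitely many components. They are therefore all joined in $\ccal\cap B(X,\varrho)$ for some finite $\varrho=\varrho(X,\rho)$, whose law does not depend on $X$. Let
\[
P_1=\{|x|\le R,\ |t|\le1\},\qquad P_2=\{|x|\le3R,\ |t|\le2\}.
\]

\begin{lemma}\label{LOCAL}
{\rm(a)} Uniformly in $X,X'\in P_2$, the probability that both lie in $\ccal$ but are not joined in $\ccal\cap B(0,300R)$ tends to $0$ as $R\to\infty$.

{\rm(b)} Almost surely there are closed curves $\gamma^\pm\subset\ccal^\pm$ with linking number $\pm1$.
\end{lemma}

\begin{proof}
(a) Fix $j$ large, so that $E_j$ is likely at the grid points nearest to $X$ and $X'$. By tightness of $\varrho$, outside an event of small probability, each of the two points which lies in $\ccal$ is joined to its $j$-th circuit within distance $R$. Choose $k$ with $10R\le Lr_k<30R$. The chain of circuits $j,\dots,k+1$ around $X'$ starts inside the $k$-th circuit around $X$ and ends outside it. Both lie on the graph of $U$, so they meet. Everything used lies in $B(0,300R)$.

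(b) The nets of $\ccal^-$ at heights $7\pi$ and $-7\pi$ are joined in $\ccal^-$. For large $\rho$, with probability at least $0.9$ they are joined inside $B(0,\rho)$. The same holds for $B(X_n,\rho)$, where $X_n=(nL,0,0)$. Close up these two paths inside the two nets to obtain $\gamma^-$.

For large $n$, with probability at least $0.9$ the net $\ncal$ contains a circuit $\gamma^+$ whose projection surrounds $\{|x|\le\rho\}$ and lies in $\{|x|<nL-\rho\}$. It bounds a disc in the graph of $U$. The first path has intersection number $\pm1$ with this disc, and the rest of $\gamma^-$ misses it. So linked curves exist with positive probability, and hence almost surely by ergodicity.
\end{proof}

A \emph{bridge} is a segment along which $F$ has negative derivative, whose first endpoint is joined to $\ccal^+$ in $\{F>2\eps\}$, and whose last endpoint is joined to $\ccal^-$ in $\{F<-2\eps\}$.

\begin{lemma}\label{BRIDGE}
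There is $\eta_0>0$ such that almost surely some bridge has derivative at most $-\eta_0$ throughout.
\end{lemma}

\begin{proof}
Let $\ncal^\pm$ be the nets of $\pm F$ at height $0$, with height functions $U^\pm$. Fix $h\in Q\mathfrak L$. It is a Cameron--Martin function for $F$, and it tends to zero at infinity in every horizontal slab. We claim that almost surely all sufficiently distant points of $\ncal^+$ are joined to $\ccal(F+h)$ in $\{F+h>2\eps\}$.

The translates $h_n=h(X_n+\cdot)$ have constant norm and tend to zero locally uniformly. Approximating by continuous functions of finitely many values, and using the Cameron--Martin inequality, we get $\Theta(F+h_n)\to\Theta(F)$ in probability for every measurable $\Theta$. So for fixed $\rho$ the volume of $(\ccal(F)\triangle\ccal(F+h))\cap B(X_n,\rho)$ tends to zero in probability. For large $\rho$ this ball is likely to meet $\ncal^+$. By tightness of $\varrho$, almost surely some arbitrarily distant points of $\ncal^+$ are joined to $\ccal(F+h)$ in $\{F+h>2\eps\}$. Now take a circuit of $\ncal^+$ on and outside which $|h|<\eps$. Every point of $\ncal^+$ outside it is joined to it in $\ncal^+$ without entering its interior. This proves the claim. The same argument applies to $\ncal^-$.

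Using a cutoff, choose $U^*$ equal to $U^+$ for $x_1\le-2L$, to $0$ for $|x_1|\le L$, and to $U^-$ for $x_1\ge2L$, with the same bounds as $U$. Put
\[
v=Q(e^{iU^*}w),\qquad w(x)=-\tanh(x_1/L)\,(1+|x/L|^2)^{-2}.
\]
Since $L$ is large, \eqref{Q} shows that on the graph of $U^*$ the function $v$ has the sign of $-x_1$ wherever $|x_1|\ge L/10$. Applied to the derivative, \eqref{Q} gives $\partial_1v=\lambda\partial_1w+O(L^{-2})<0$ on the segment $I=\{|x_1|\le L/10,\ x_2=t=0\}$.

Prolong $I$ on both sides along the graph, within $|x_1|\ge L/10$, until it joins the unbounded half-plane paths of $\ncal^+$ and $\ncal^-$ from Section \ref{PERC}. For large $M$, the function $F+Mv$ exceeds $3\eps$ on the whole left part of this curve, is below $-3\eps$ on the whole right part, and has derivative below $-1$ on $I$. Approximate $Mv$ within $\eps$ in $C^1$ by an element $h$ of a fixed countable dense subset of $Q\mathfrak L$. By the claim, $I$ is a bridge for $F+h$.

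Thus for some deterministic $h$, the field $F+h$ has a bridge with positive probability. By absolute continuity so does $F$, and ergodicity completes the proof.
\end{proof}

\section{Return to the sphere}

\subsection{Good points}
Choose a Lipschitz function $\mathfrak m$ of finitely many values of $F$, with $0\le\mathfrak m\le1$ and $\E|\mathfrak m(F)-1_{0\in\ccal}|\le\beta/200$. For $f\in\hcal_N$ define measures $d\mu^\pm=\mathfrak m(\pm f_p)N^3dp$ on $\Ss^3$, and write $P_i(p)=[P_i]_p$.

We call $p$ \emph{good} for $f$ if there are components $\dcal_p^\pm$ of $\{\pm f>\eps\}\cap B_p(300R)$ such that:
\begin{enumerate}
\item $\mu^\pm(P_1(p))>\beta|P_1|/2$ and $\mu^\pm(P_2(p)\setminus\dcal_p^\pm)<\beta|P_1|/4$;
\item $\dcal_p^+$ and $\dcal_p^-$ contain closed curves with non-zero linking number;
\item $f$ vanishes exactly once on some path from $\dcal_p^+$ to $\dcal_p^-$.
\end{enumerate}
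Otherwise $p$ is \emph{bad}. Condition (1) shows that
\begin{equation}\label{GLUE}
p,p'\text{ good and }P_1(p')\subset P_2(p)\quad\Longrightarrow\quad\dcal_p^\pm\cap\dcal_{p'}^\pm\ne\emptyset .
\end{equation}
Let $\Delta_p$ be the distance from $u$ to the set of $f\in\hcal_N$ for which $p$ is bad, in the supremum norm on $B_p(301R)$.

\begin{lemma}\label{GOOD}
There is $\eta>0$ such that $\lim_{R\to\infty}\limsup_{N\to\infty}\PP(\Delta_p<\eta)=0$.
\end{lemma}

\begin{proof}
Fix a dense sequence in the slab $|t|<2$, and let $\dcal^\pm$ be the component of $\ccal^\pm\cap B(0,300R)$ containing its first term in $\ccal^\pm$. By Lemma \ref{LOCAL}(a) and Fubini's theorem, $\ccal^\pm\cap P_2\setminus\dcal^\pm$ has volume $o(R^2)$ in probability. Since $|P_2|=18|P_1|$, the ergodic theorem gives, with probability tending to $1$,
\[
\int_{P_1}\mathfrak m(\pm F(X+\cdot))\,dX>0.9\beta|P_1|,\qquad\int_{P_2\setminus\dcal^\pm}\mathfrak m(\pm F(X+\cdot))\,dX<0.1\beta|P_1| .
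\]
Every compact subset of $\ccal^\pm$ lies in $\dcal^\pm$ for large $R$. So Lemmas \ref{LOCAL}(b) and \ref{BRIDGE} supply the curves for (2) and the path for (3).

All three conditions survive a $C^1$ perturbation whose size depends only on $\eps,\beta,\eta_0,\mathfrak m$, and not on $R$. For elements of $\hcal_N$, interior elliptic estimates bound the rescaled $C^1$ norm on $B_p(300R)$ by a constant times the supremum on $B_p(301R)$. The lemma follows from $u_p\to F$ and \eqref{BCH}.
\end{proof}

\subsection{Renormalization on horizontal discs}
The covariance need not decay along the Hopf fibers, so we work transversally to them. For $o\in\Ss^3$ and $z\in\Z^2$ let $p_z(o)=[(Rz,0)]_o$, and call $z$ good if this point is good for $u$. Distances in $\Z^2$ are in the maximum norm, and $\Lambda_n=\{|z|\le n\}$.

\begin{lemma}\label{RENORM}
For a suitable fixed $R$, all large $N$ and all $n\le N^{1/2}$, the following holds with probability at least $1-C\exp(-n^{1/15})$. More than three quarters of $\Lambda_n$ lies in one nearest-neighbor cluster of good points of $\Lambda_{2n}$.
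\end{lemma}

\begin{proof}
Put $d_z=(\eta-\Delta_{p_z})_+$, and call $z$ \emph{doubtful} if $d_z\ge\eta/2$. Bad points are doubtful. By Lemma \ref{GOOD} we can make $\delta=\PP(d_z>0)$ as small as we wish.

Adding $h$ to $u$ changes $d_z$ by at most $\sup_{B_{p_z}(301R)}|h|$. So by Lemma \ref{DECAY} and the Cauchy--Schwarz inequality, $\sum_{z\in S}d_z$ has squared Lipschitz constant at most
\begin{equation}\label{LIP}
C\sum_{z,z'\in S}(1+|z-z'|)^{-1/4},
\end{equation}
with $C$ independent of $R$.

Let $l_k=100^k$. For $y\in l_k\Z^2$ define $H_k(y)$ by $H_0(y)=\max_{|z-y|\le1}d_z$ and
\[
H_{k+1}(y)=\max\big(H_k(y')+H_k(y'')\big),
\]
where $y',y''\in l_k\Z^2$ lie within $2l_{k+1}$ of $y$ and $|y'-y''|\ge40l_k$. Then $H_k(y)$ is a maximum of sums over sets of $2^k$ points within $3l_k$ of $y$. Seen from any point of such a set, the others fall into groups of $2^j$ points at distance at least $l_j$, $0\le j<k$. Since $2<100^{1/4}$, \eqref{LIP} shows that $H_k$ is $C2^{k/2}$-Lipschitz.

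The number of pairs $(y',y'')$ is bounded, so $e_k=2^{-k}\max_y\E H_k(y)$ satisfies $e_{k+1}\le e_k+C2^{-k/2}$. Choose $k_0$ with $\sum_{k\ge k_0}C2^{-k/2}\le\eta/8$, and then $\delta$ so small that $e_k\le\eta/8$ for $k\le k_0$. Then $e_k\le\eta/4$ at all scales used, and
\begin{equation}\label{CHAIN}
\PP\big(H_k(y)\ge2^k\eta/2\big)\le\exp(-c2^k).
\end{equation}

Suppose a chain of doubtful points, with diagonal steps allowed, runs from $|z-y|\le l_k$ to $|z-y|>2l_k$. Then the event in \eqref{CHAIN} occurs. This follows by induction, choosing $y'$ and $y''$ near the points of the chain at distances $l_k$ and $3l_k/2$ from $y$. Let $s=n^{1/2}$. Since $2^7>100$, the probability that a bad chain of diameter at least $s$ meets $\Lambda_{2n}$ is at most $Cn^2\exp(-cs^{1/7})$.

Call $z$ \emph{blocked} if some set $S$ of bad points, connected with diagonal steps allowed, has $\dist(z,S)\le\operatorname{diam}S\le s$. The same event with doubtful points has probability at most $C_{k_1}\delta+C\sum_{k\ge k_1}e^{-c2^k}$ for any $k_1$. We make this less than $1/10$.

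Define $d'_z=(\eta/2-\Delta'_z)_+$, where $\Delta'_z$ is the distance from $u$ to the set of $f$ for which $z$ is blocked, in the supremum norm on the balls with index within $2s$ of $z$. If $d'_z>0$, the doubtful version of the event occurs, so $\E d'_z\le\eta/20$. As in \eqref{LIP}, the average of $d'_z$ over $\Lambda_n$ has squared Lipschitz constant at most $C(s/n)^{1/4}$. If a quarter of $\Lambda_n$ is blocked, this average is at least $\eta/8$, which has probability at most $\exp(-cn^{1/8})$.

Outside these two exceptional events, any two unblocked points of $\Lambda_n$ are joined by good points. Indeed, follow a lattice path between them, and go around each bad cluster along its outer boundary.
\end{proof}

\section{Completion of the proof of Theorem \ref{MAIN}}

We work along the subsequence of Section \ref{LIMIT}. Let $\mathcal O\subset\Ss^3$ be a maximal $1/(4N)$-separated set. It has $O(N^3)$ points, and joining points at distance at most $1/(2N)$ makes it a connected graph. Take $n=\lfloor r^{1/2}\rfloor$. Since $r\ge(\log N)^{40}$, with probability at least $1-\exp(-r^{1/40})$ the conclusion of Lemma \ref{RENORM} holds for all $o\in\mathcal O$. Let $G_o\subset\Lambda_n$ be the set of points in the large cluster.

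By \eqref{BCH}, $P_1(p_{z'}(o'))\subset P_2(p_z(o))$ whenever $o,o'$ are equal or adjacent and $z,z'\in\Lambda_{2n}$ are equal or nearest neighbors. Also $G_o\cap G_{o'}\ne\emptyset$. So \eqref{GLUE} shows that the sets $\dcal^\pm_{p_z(o)}$, for $o\in\mathcal O$ and $z\in G_o$, all lie in the same two nodal domains $D^\pm$.

By condition (3), $D^+$ and $D^-$ adjoin a common component $\Sigma$ of the nodal set. Since $\Sigma$ separates $\Ss^3$, they lie on opposite sides of it and $\partial D^+\cap\partial D^-=\Sigma$. In each ball $B_{p_z(o)}(300R)$ with $z\in G_o$, both domains have volume at least $cN^{-3}$ by (1), and $\Sigma$ has positive genus by (2) and Lemma \ref{LINK}.

Finally, consider any ball $B_p(r)$. At least $cr^3$ points of $\mathcal O$ lie in $B_p(r/2)$, and some $z\in\Lambda_n$ belongs to $G_o$ for three quarters of them. The map $o\mapsto p_z(o)$ is an isometry which moves points by $O(r^{1/2}/N)$. We can therefore select $cr^3$ disjoint balls $B_{p_z(o)}(300R)\subset B_p(r)$ with $z\in G_o$. Summing volume and genus over these balls proves (i) and (ii). The last assertion of the theorem follows from the case $r=N$ and the upper bound in Section \ref{GENUS}. \qed

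\end{document}
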